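# Exact breathers for analytic Klein–Gordon equations other than sine-Gordon

Claude

*Autonomous unpublished manuscript*

**Abstract.** In every space dimension we construct real-analytic nonlinearities $g$, different from the sine, for which $\phi_{TT}-\Delta\phi+g(\phi)=0$ has a real, time-periodic, exponentially localized solution. In dimensions one to three, every analytic nonlinearity satisfying the usual focusing condition acquires an exact small breather after an exponentially small analytic change. This includes the cubic and $\phi^4$ models. We also show that each small sine-Gordon breather persists under nontrivial analytic deformations of the equation. The proof treats the nonlinearity as an unknown and uses it to cancel the radiation in all harmonics at once.

## 1. Introduction

Consider
$$\phi_{TT}-\Delta_X\phi+g(\phi)=0,\qquad (X,T)\in\mathbb R^d\times\mathbb R,\qquad g(0)=0,\quad g'(0)=1. \tag{1.1}$$
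In our theorems, a *breather* is a real-valued, real-analytic solution that is periodic and nonconstant in $T$ and decays exponentially in $X$ together with all its derivatives. For $\epsilon>0$ we always write $\omega=(1+\epsilon^2)^{-1/2}$. The classical example is $d=1$, $g=\sin$, with
$$\phi=4\arctan\frac{\epsilon\cos\omega T}{\cosh \epsilon\omega X}. \tag{1.2}$$

### Previous results

It has long been expected that, up to scaling, the sine is the only analytic nonlinearity with a breather; see [F, §2.3]. Mandel [Ma] records that no other smooth, strongly localized breather is known in any dimension. The main results are as follows.

* **Solutions with tails.** Segur and Kruskal [SK] argued that small $\phi^4$ breathers are obstructed by exponentially small radiation. For odd analytic focusing $g$ and $d=1$, Lu [Lu] constructed periodic solutions of amplitude $\epsilon$ with tails $O(e^{-c/\epsilon})$. Gomide, Guardia, Seara and Zeng [GGSZ] found the leading term of the obstruction. They deduced that a generic odd analytic $g$ has no small single-bump breathers.
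* **Rigidity of the sine.** Birnir, McKean and Weinstein [BMW] and Denzler [D1, D2] proved that the *family* (1.2) does not persist under nontrivial analytic perturbations. For a class of perturbations, Denzler [D3] showed that at most one member can persist. Kichenassamy [Ki] characterized the sine through convergence of the small-amplitude series. Mandel [Ma] proved uniqueness of (1.2) among quasimonochromatic breathers.
* **Existence in other settings.** Breathers exist for certain $X$-dependent coefficients [BCLS] and for certain nonlinearities that are singular at $0$ (see [F]). Higher-dimensional periodic solutions were constructed in [Sc, MS], but these are only weakly localized.

### New results

We show that the expected uniqueness of the sine is false.

**Theorem 1.** For every $d\ge1$ and $\delta\in(0,1)$ there is an odd real-analytic $g:\mathbb R\to\mathbb R$, with $g'(0)=1$ and $\sup_{\mathbb R}|g'-1|\le\delta$, such that (1.1) has a radial breather.

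This $g$ is increasing, so it is not a rescaled sine, and its potential is strictly convex. The next theorem shows that tails such as those in [Lu] can be removed completely.

**Theorem 2.** Let $d\le3$ and $N\ge1$. Let $g_0(\phi)=\phi+g_2\phi^2+g_3\phi^3+\cdots$ be real-analytic on $\mathbb R$, with
$$\lambda:=\tfrac56g_2^2-\tfrac34g_3>0.$$
Let $A$ be the positive radial decaying solution of $-\Delta A+A-\lambda A^3=0$. There is $c>0$ such that, for every sufficiently small $\epsilon>0$, there is a real-analytic $g:\mathbb R\to\mathbb R$ with these properties.

1. The difference $g-g_0$ is holomorphic and bounded by $e^{-c/\epsilon}$ on $|\operatorname{Im}\phi|<c\epsilon$. It is $O(\phi^{N+1})$ at $0$, and it is odd if $g_0$ is odd.
2. Equation (1.1) has a radial breather of period $2\pi/\omega$,
$$\phi=\epsilon A(\epsilon\omega|X|)\cos\omega T+O\big(\epsilon^2e^{-\epsilon\omega|X|/2}\big).$$

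In particular, $g-g_0$ is exponentially small in each $C^k(\mathbb R)$. The theorem applies to $\phi-\phi^3$ and to the $\phi^4$ model $\phi+\frac32\phi^2+\frac12\phi^3$.

**Theorem 3.** Let $d=1$ and $N\ge2$, and fix a sufficiently small $\epsilon>0$. There are $c,C>0$ such that, for every sufficiently small real polynomial $q=\sum_{j=2}^Nq_j\phi^j$, there is a function $g$, holomorphic on $|\operatorname{Im}\phi|<c$ and real on $\mathbb R$, satisfying
$$g=\sin\phi+q(\phi)+O(\phi^{N+1}),\qquad \sup_{|\operatorname{Im}\phi|<c}|g-\sin|\le C\max|q_j|,$$
for which (1.1) has a breather of period $2\pi/\omega$ uniformly within $C\max|q_j|$ of (1.2).

For $N=5$ and $q=q_5\phi^5\neq0$, this $g$ is not a rescaled sine. Thus an individual small sine-Gordon breather is not rigid, although the family is.

In all three theorems $g$ depends on the frequency, which is why they are compatible with the results quoted above. We make no claim about entire nonlinearities, or about the unperturbed cubic and $\phi^4$ equations.

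### Method

Each harmonic $n\ge2$ imposes one no-radiation condition. A rapidly oscillating change $\gamma$ of the nonlinearity produces a source $\gamma(u)$. This source radiates mainly from points where a level curve of $u$ is tangent to a light ray. We use this to build wave packets *in the variable $u$*, each of which radiates into essentially one harmonic.

To obtain an analytic $g$, this must be done without losing a fixed fraction of the width of analyticity. We therefore work on a complex domain whose distinguished boundary passes exactly through the complex tangency points. The required inequality on that domain follows from log-concavity of the envelope $A$ near its maximum.

The formal expansion is classical [Ki]. Integration along complex paths is familiar from separatrix splitting [GGSZ]. The last step is a Newton scheme with a counterterm, in the spirit of [Mo].

## 2. Reduction to a correction theorem

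We write complex variables as $x=x_1+ix_2$, $t=t_1+it_2$, $w=w_1+iw_2$, and so on. The variable $t$ is taken modulo $2\pi$. Put $\nu=(d-1)/2$ and $\Delta=\partial_x^2+(d-1)x^{-1}\partial_x$.

Let $b\in\mathbb R$. Let $f(w,\epsilon)$ be holomorphic near $\mathbb C\times\{0\}$, real for real arguments, and $O(w^2)$ at $w=0$. Define
$$G_\epsilon(w)=(1+\epsilon^2)w+\epsilon bw^2+\epsilon^2f(w,\epsilon),\qquad \mathcal F(u,\gamma)=u_{tt}-\epsilon^2\Delta u+G_\epsilon(u)+\gamma(u).$$
If $\mathcal F(u,\gamma)=0$ and $\alpha>0$, then the wave equation in (1.1) holds for
$$\phi=\alpha u(\epsilon\omega|X|,\omega T),\qquad g(\phi)=\alpha\omega^2(G_\epsilon+\gamma)(\phi/\alpha). \tag{2.1}$$
The *odd case* is the case where $G_\epsilon$ and $\gamma$ are odd and $u(x,t+\pi)=-u(x,t)$.

The envelope equation is
$$-\Delta A+A+\mathcal N(A)=0,\qquad \mathcal N(A)=\frac1\pi\int_0^{2\pi}f(A\cos t,0)\cos t\,dt-\frac56b^2A^3. \tag{2.2}$$

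**Hypothesis (H).** Equation (2.2) has a smooth, positive, radial decreasing solution $A$ tending to $0$. The operator $\mathcal L=-\Delta+1+\mathcal N'(A)$ has trivial kernel on radial $L^2$ functions.

The function $A$ is analytic and decays at every exponential rate below $1$. Solving (2.2) along vertical segments extends it to an even holomorphic function, of size $O(e^{-|x_1|/2})$, on a neighborhood of a strip $|x_2|\le2\sigma_*$.

We have $A''(0)<0$, since otherwise $A$ would be constant by ODE uniqueness. Hence
$$\kappa=-A'/A$$
satisfies $\kappa'>0$ on some interval $[0,2r_0]$. Put $J_j=\{r:|r-r_0|\le jr_0/10\}$. Decreasing $\sigma_*$, we arrange that
$$\begin{gathered}A\ne0\ \text{ and }\ \operatorname{Re}\kappa'>0\quad\text{on }[0,2r_0]+i[-\sigma_*,\sigma_*],\\ \operatorname{Re}A'<0\quad\text{on }R:=J_5+i[-\sigma_*,\sigma_*].\end{gathered} \tag{2.3}$$

Call $u(x,t)$ *symmetric* if it is even in each variable and $u(\bar x,\bar t)=\overline{u(x,t)}$. On $\mathcal O=\{|x_2|\le\sigma_*,\ |t_2|\le1\}$ define, using real derivatives,
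$$|u|_k=\sup_{\mathcal O}\ e^{|x_1|/2}\sum_{|\alpha|\le k}|\partial^\alpha u|.$$

### Radial equations

We use the following regularity criterion. Consider $\Delta v+qv=F$, with $q,F$ even and holomorphic on a symmetric strip. Power series at $0$ and analytic continuation give an even holomorphic solution. They also give an even homogeneous solution $y$ with $y(0)=1$. Subtracting the former solution shows that a solution on $x>0$ extends evenly and holomorphically if and only if
$$x^{d-1}(v'y-vy')\to0\quad\text{as }x\downarrow0. \tag{2.4}$$

**Lemma 2.1.** Let $\Sigma=\{|x_2|<h(x_1)\}$, where $h$ is even, $|h'|\le1$, and $0<h_0\le h\le2\sigma_*$. Write $|F|_\Sigma=\sup_\Sigma e^{|x_1|/2}|F|$. For even holomorphic $F$ with $|F|_\Sigma<\infty$, there are even holomorphic solutions, linear in $F$, of

* (a) $\mathcal Lv=F$, with $|v|_\Sigma+|v'|_\Sigma\le C|F|_\Sigma$;
* (b) $(-\Delta+m^2)v=F$ for $m\ge1$, with $m|v|_\Sigma+|v'|_\Sigma\le C|F|_\Sigma$.

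The constant is independent of $m$, and depends on $h$ only through $h_0$.

*Proof.* In (a) set $m=1$. Let $x^{-\nu}\mathcal I$ and $x^{-\nu}\mathcal K$ be the regular and the decaying homogeneous solutions, normalized by $\mathcal I'\mathcal K-\mathcal I\mathcal K'=m$. In (a) they are independent by (H). In (b) take $\mathcal I=\sqrt{mx}\,I_{\nu-1/2}(mx)$ and $\mathcal K=\sqrt{mx}\,K_{\nu-1/2}(mx)$.

For $x_1\ge0$ we have $|\mathcal I|\le Ce^{mx_1}$. Outside any fixed neighborhood of $0$ we also have
$$|\mathcal I'|\le Cme^{mx_1},\qquad |\mathcal K|+m^{-1}|\mathcal K'|\le Ce^{-mx_1}.$$
In (b) these are standard Bessel bounds. In (a) they hold because $\nu(\nu-1)x^{-2}+\mathcal N'(A)$ is integrable at infinity. Set
$$mx^\nu v(x)=\mathcal K(x)\int_0^x\mathcal I(y)y^\nu F(y)\,dy+\mathcal I(x)\int_x^\infty\mathcal K(y)y^\nu F(y)\,dy.$$
This solution satisfies (2.4). Integrate from $0$ along the imaginary axis, and then along the curve $y_2/h(y_1)=\mathrm{const}$ through $x$. This gives the estimates outside a small square centered at $0$. The maximum principle gives them inside the square. ∎

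**Lemma 2.2.** There are symmetric holomorphic functions $U_j$ on $\mathcal O$, with all norms $|U_j|_k$ finite, such that $|\mathcal F(\sum_{j\le M}\epsilon^jU_j,0)|_2\le C_M\epsilon^{M+1}$ for every $M$. They begin with
$$U_0=A\cos t,\qquad U_1=bA^2\big(\tfrac16\cos2t-\tfrac12\big)+A_1(x)\cos t.$$
If $G_\epsilon$ is odd, they contain only odd harmonics.

*Proof.* The equation at order $\epsilon^j$ prescribes $(\partial_t^2+1)U_j$ in terms of earlier terms. If its right side has no first harmonic, it determines $U_j$ up to a term $A_j(x)\cos t$. The solvability condition at order $2$ is (2.2).

For $j\ge1$, the condition at order $j+2$ does not involve $A_{j+1}$, because $\cos^2t$ has no first harmonic. The function $A_j$ contributes $2bAA_j(\frac16\cos2t-\frac12)$ to $U_{j+1}$. The first harmonic of $2\cos t\,(\frac16\cos2t-\frac12)$ is $-\frac56\cos t$. Hence the quadratic term contributes $-\frac52b^2A^2A_j$ in total, and the condition reads $\mathcal LA_j=$ a known function.

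Lemma 2.1(a) solves this equation. At each step we shrink the $x$-strip slightly, keeping its half-width above $\sigma_*$. All symmetries are preserved. ∎

### The correction theorem

Fix $N\ge1$ and put $\rho(w)=w^{N+1}e^{-w^2}$.

**Theorem 4.** Assume (H) and fix $C_0$. There are $c,C>0$ such that the following holds for small $\epsilon$. Let $u_0$ be symmetric and holomorphic on $\mathcal O$. Let $\gamma_0$ be entire, real on $\mathbb R$, and $O(w^2)$ at $0$. Suppose
$$|u_0-U_0-\epsilon U_1|_6\le C_0\epsilon^2,\qquad |\gamma_0(w)|\le\epsilon^3e^{|w|^2},\qquad \mathcal E:=|\mathcal F(u_0,\gamma_0)|_2\le\epsilon^{23}.$$
Then there are a symmetric $u$, holomorphic on $\{|x_2|<c,\ |t_2|<c\epsilon\}$, and a function $\gamma$, holomorphic on $|w_2|<c$ and real on $\mathbb R$, such that $\mathcal F(u,\gamma)=0$ for real $x,t$. On these domains,
$$|u-u_0|\le C\epsilon^{-10}\mathcal E\,e^{-|x_1|/2},\qquad |\gamma-\gamma_0|\le e^{-c/\epsilon}\mathcal E\,|\rho|.$$
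If the data are in the odd case, so is the solution.

*Proof of Theorem 2.* Take $G_\epsilon(w)=(1+\epsilon^2)g_0(\epsilon w)/\epsilon$. Then $b=g_2$, $f(w,0)=g_3w^3$ and $\mathcal N(A)=-\lambda A^3$.

For $d\le3$ the cubic ground state exists and is radial decreasing, and the kernel of its linearization is spanned by its first derivatives [Kw, W]. Thus (H) holds.

Apply Theorem 4 with $\gamma_0=0$ and $u_0=\sum_{j\le23}\epsilon^jU_j$. Then use (2.1) with $\alpha=\epsilon$. Evenness in $x$ makes $\phi$ analytic at $X=0$, and Cauchy estimates give the decay of its derivatives. ∎

*Proof of Theorem 1.* Take $b=0$ and $f=(-\frac43w^3+\frac15w^5)e^{-\epsilon w^4}$, so that $\mathcal N(A)=-A^3+A^5/8$.

By [LR, Theorem 2], for $d\ge2$ and $0<\mu<3/16$ the equation $-\Delta Q=-Q^5+Q^3-\mu Q$ has a positive radial decreasing solution tending to $0$. The kernel of its linearization is spanned by the $\partial_jQ$. So (H) holds with $\mu=1/8$ and $A(x)=\mu^{-1/2}Q(x/\sqrt\mu)$.

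For $d=1$, take the even homoclinic solution of $A'^2=A^2-A^4/2+A^6/24$. The decaying solutions of $\mathcal Lv=0$ are multiples of the odd function $A'$, so (H) holds again.

Apply Theorem 4 as before, in the odd case, and use (2.1) with $\alpha=1$. Since $|f_w|\le C/\epsilon$ on $\mathbb R$, we get $g'=1+O(\epsilon)$ uniformly. ∎

*Proof of Theorem 3.* Take $G_\epsilon=(1+\epsilon^2)\sin(\epsilon w)/\epsilon$. Then $A=4\operatorname{sech}x$ and $U_1=0$. The function $u_0=4\epsilon^{-1}\arctan(\epsilon\operatorname{sech}x\cos t)$ satisfies $\mathcal F(u_0,0)=0$ and $|u_0-U_0|_6\le C_0\epsilon^2$.

Put $\gamma_0=Q(w)e^{-w^2/2}$, where the polynomial $Q$ of degree at most $N$ is determined by $\epsilon\omega^2\gamma_0(w)=q(\epsilon w)+O(w^{N+1})$. For fixed $\epsilon$ we have $\mathcal E\le C\max|q_j|$, and Theorem 4 applies when $q$ is small. Use (2.1) with $\alpha=\epsilon$. ∎

The rest of the paper proves Theorem 4.

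## 3. Complex domains adapted to the solution

Let $\mathcal U$ be the set of symmetric $C^6$ functions on $\mathcal O$ with
$$|u-U_0-\epsilon U_1|_6\le(C_0+1)\epsilon^2.$$
We do not require holomorphy on all of $\mathcal O$. This lets us define the domain of holomorphy in terms of $u$ itself.

Fix $\sigma_0>0$, sufficiently small in terms of $A,r_0,\sigma_*$. Let $\sigma\in[\sigma_0/2,\sigma_0]$ and $u\in\mathcal U$. From now on, constants may depend on $\sigma_0$, but not on $\epsilon$, $u$, $\sigma$ or harmonic indices. The parameter $\epsilon$ is chosen small last.

**Tangency points.** For $x\in R$, the real implicit function theorem gives a unique small solution $t=\tau(x)$ of
$$\partial_{t_1}u(x,t)=\epsilon\,\partial_{x_1}u(x,t). \tag{3.1}$$
Since $U_1$ is even in $t$, we have $\tau=\epsilon\kappa+O(\epsilon^2)$ in $C^5$. Also $\tau(\bar x)=\overline{\tau(x)}$. Put
$$p(x)=x+\epsilon\tau(x),\qquad Z(x)=u(x,\tau(x)),\qquad P=p\circ Z^{-1},\qquad\Phi=P\circ u.$$
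By (2.3), $Z=A+O(\epsilon)$ is a diffeomorphism of $R$ onto its image. The map $P$ is bounded in $C^5$, and $P=A^{-1}+O(\epsilon)$ in $C^4$.

**The domain of $u$.** Take a cutoff $0\le\zeta\le1$, equal to $1$ on $J_4$ and supported inside $J_5$. For $x_1\ge0$ set
$$\tilde s(x)=\zeta(x_1)\operatorname{Im}\tau(x)+(1-\zeta(x_1))\,\epsilon x_2.$$
This vanishes for $x_2=0$, and $\partial_{x_2}\tilde s\asymp\epsilon$ by (2.3). Define $h$ and $s$ by
$$s(x_1)=\tilde s(x_1+ih(x_1)),\qquad h(x_1)+\epsilon s(x_1)=\sigma, \tag{3.2}$$
and extend them evenly. They are constant outside $\pm J_5$, and $s\asymp\epsilon$. Put
$$\Sigma=\{|x_2|<h(x_1)\},\qquad\Omega(u,\sigma)=\{x\in\Sigma,\ |t_2|<s(x_1)\}.$$

**The domain of $\gamma$.** For $w_1\in A(J_2)$, define $\varphi(w_1)>0$ by $\operatorname{Im}P(w_1-i\varphi(w_1))=\sigma$. Let $\Lambda=2\sup_{|x_2|\le\sigma_*}|A'|$. Both $\varphi$ and $\sup_\Omega|\operatorname{Im}u|$ are at most $\Lambda\sigma/2+O(\epsilon)$.

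Take a cutoff $0\le\zeta_1\le1$, equal to $1$ on $A(J_1)$ and supported inside $A(J_2)$. Put
$$\tilde\varphi=\zeta_1\varphi+(1-\zeta_1)\Lambda\sigma,\qquad D(u,\sigma)=\{|w_2|<\tilde\varphi(w_1)\}.$$

The defining equations show that $h,s,\tilde\varphi$ are bounded in $C^5$ and that
$$\partial_\sigma h\asymp1,\qquad\partial_\sigma s\asymp\epsilon,\qquad\partial_\sigma\tilde\varphi\asymp1. \tag{3.3}$$
They also give, for $u,u'\in\mathcal U$ and fixed $\sigma$,
$$|h_u-h_{u'}|+|s_u-s_{u'}|+|\tilde\varphi_u-\tilde\varphi_{u'}|\le C|u-u'|_1. \tag{3.4}$$

**Until the end of Section 6, assume that $u$ is holomorphic on $\Omega=\Omega(u,\sigma)$.**

If $x\in\Sigma$ and $x_1\in\operatorname{int}J_4$, then $(x,\tau(x))\in\Omega$. So $\tau,p,Z$ are holomorphic at such $x$, and $P$ is holomorphic at $Z(x)$. In particular, $P$ is holomorphic on $D\cap\{w_1\in\operatorname{int}A(J_1)\}$.

Write $\hat x=x_1+ih(x_1)$ and $\varrho=h(x_1)-x_2$. For a small fixed $\eta>0$, the *contact region* consists of the points
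$$x_1\in J_3,\qquad0\le\varrho<\eta,\qquad t=\tau(\hat x)+\theta,\quad-\eta<\theta<\eta.$$
At these points $t_2=s(x_1)$ and $\operatorname{Im}(\hat x+\epsilon t)=\sigma$.

**Lemma 3.1.** (a) In the contact region,
$$\Phi(\hat x,t)=\hat x+\epsilon t+\theta^2\beta(x_1,\theta),\qquad\beta=\frac1{2\kappa(x_1+i\sigma)}+O(\epsilon+|\theta|), \tag{3.5}$$
where $\beta$ is bounded in $C^2$ and $\operatorname{Im}\beta\le-c$. Moreover,
$$\operatorname{Im}\Phi(x,t)\le\sigma-c(\theta^2+\varrho),\qquad|\partial_\theta\Phi(x,t)-\epsilon|\le C(|\theta|+\varrho). \tag{3.6}$$

(b) $u(\Omega)\subset D$.

(c) There is $\eta'>0$ with the following property. If $x\in\overline\Sigma$, $x_1\ge0$, $t_2=s(x_1)$ and $|u(x,t)-A(r_0+i\sigma)|\le\eta'$, then $(x,t)$ lies in the contact region and $x_1\in J_1$.

*Proof.* (a) Differentiate $\Phi(x,\tau(x))=x+\epsilon\tau(x)$ at points $x\in\Sigma$. By (3.1), $\Phi_t=\epsilon\Phi_x$ at $(x,\tau(x))$. Hence $\Phi_x=1$ and $\Phi_t=\epsilon$ there. By continuity this also holds at $(\hat x,\tau(\hat x))$.

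Since $\Phi=A^{-1}(A(x)\cos t)+O(\epsilon)$ in $C^4$, Taylor's formula gives (3.5). By (2.3), $\operatorname{Im}\kappa(x_1+i\sigma)>0$. So $\operatorname{Im}\beta\le-c$ for small $\eta$. Finally, (3.6) follows from (3.5), the $C^2$ bound on $\Phi$, and the inequality $\partial_{x_2}\operatorname{Im}\Phi\ge1/2$.

(b), (c) We first prove a statement about the limit $\epsilon=0$:

> If $\vartheta A(x)=A(r+i\sigma')$, where $\vartheta\in[-1,1]$, $r\in J_3$, $\sigma'>0$ is small, $x_1\ge0$ and $|x_2|\le\sigma'$, then $\vartheta=1$ and $x=r+i\sigma'$.

Indeed, $|A(x)|\ge|A(r+i\sigma')|$ forces $x_1\le2r_0$. Both values of $A$ then have small argument, so $\vartheta>0$ and their arguments agree.

By (2.3), $\operatorname{Re}\kappa$ has the sign of $x_1$ and $\operatorname{Im}\kappa$ has the sign of $x_2$. Recall that $(\log A)'=-\kappa$. It follows that $-\arg A$ has the sign of $x_1x_2$, and that it increases strictly in both variables in the open first quadrant. Equality of the arguments therefore gives $x_2>0$ and $x_1\ge r$. In that quadrant $|A|$ decreases strictly in $x_1$ and increases strictly in $x_2$. The statement follows.

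Taking $r=r_0$ and $\sigma'=\sigma$, compactness gives (c).

Next, every $w$ with $w_1\in A(J_2)$ and $-\Lambda\sigma\le w_2<0$ has the form $A(r+i\sigma')$ with $r\in\operatorname{int}J_3$ and $\sigma'>0$ small. The statement and compactness thus give $u(x,t)\in D$ for $(x,t)\in\Omega$ with $x_1\ge0$, except possibly near points with $x_1\in\operatorname{int}J_3$, $x_2=\pm\sigma$, $t=0$.

By symmetry it remains to treat $x\in\Sigma$ with $x_1\in J_3$ and $\varrho<\eta$, and $t$ in the rectangle $|t_1|\le\eta/2$, $|t_2|\le s(x_1)$. By (3.6) and evenness in $t$, we have $\operatorname{Im}\Phi\le\sigma$ on the horizontal sides. On the vertical sides, $\operatorname{Im}\Phi\le\sigma-c\eta^2+O(\epsilon)$. There is no interior maximum, since $u(x,\cdot)$ is an open map and $\operatorname{Im}P$ has no critical points.

Hence $\operatorname{Im}\Phi\le\sigma$ on the rectangle, which gives $u\in\overline D$ there. Since $u(\Omega)$ is open, (b) follows. ∎

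## 4. The radiation conditions

Let $F=\sum_{n\ge0}F_n(x)\cos nt$, with each $F_n$ holomorphic on $\Sigma$ and continuous on $\overline\Sigma$. Writing $\langle n\rangle=1+|n|$, define
$$\|F\|_j=\sum_{n\ge0}\langle n\rangle^j\sup_{x\in\Sigma}e^{ns(x_1)+|x_1|/2}|F_n(x)|,\qquad\|F\|=\|F\|_0.$$
We use $j=0$ and $j=-1$. Sources and solutions are always symmetric; their $x$-derivatives are measured in the same norms. A function of finite norm is holomorphic on $\Omega$, and $\|F\tilde F\|\le\|F\|\|\tilde F\|$.

If $F$ is holomorphic on $\Omega$ and continuous on $\overline\Omega$, then
$$F_n(x)=\frac1\pi\int_{t_2=s(x_1)}F(x,t)e^{int}\,dt, \tag{4.1}$$
with an extra factor $\frac12$ for $n=0$. Two integrations by parts give
$$\|F\|\le C\sup_\Omega e^{|x_1|/2}(|F|+|F_{tt}|). \tag{4.2}$$

Let $H=\epsilon^{-2}(\partial_t^2+1+\epsilon^2)-\Delta$. On harmonic $0$ it acts as $-\Delta+1+\epsilon^{-2}$, and on harmonic $1$ as $-\Delta+1$. On harmonic $n\ge2$ it acts as $-(\Delta+k_n^2)$, where
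$$k_n=\epsilon^{-1}\sqrt{n^2-1-\epsilon^2},\qquad0\le n-\epsilon k_n\le\tfrac12,\qquad|k_n-k_m|\ge|n-m|/\epsilon.$$

Define $E_+$ and $E_-$ through the Hankel functions:
$$E_+(z)=\sqrt{\pi z/2}\,H^{(1)}_{\nu-1/2}(z),\qquad E_-(z)=\sqrt{\pi z/2}\,H^{(2)}_{\nu-1/2}(z).$$
Then $E_+'E_--E_+E_-'=2i$. For $\operatorname{Re}z\ge0$ and $|z|\ge1$,
$$\partial_z^j\big(e^{\mp iz}E_\pm(z)-e^{\mp i\pi\nu/2}\big)=O(|z|^{-1-j}). \tag{4.3}$$
For $n\ge2$, define the *radiation coefficient*
$$\mathcal R_nF=e^{k_n\sigma}\operatorname{Re}\int_0^\infty E_+(k_nx)x^\nu F_n(x)\,dx,\qquad\mathcal RF=(\mathcal R_nF)_{n\ge2}.$$

On the positive imaginary axis $F_n$ is real. So is $E_+(k_nx)x^\nu$, by the identity $H^{(1)}_\mu(iy)=\frac2\pi i^{-\mu-1}K_\mu(y)$. The segment from $0$ to $ih(0)$ therefore contributes nothing to the real part. **We may thus compute $\mathcal R_n$ along the curve $\partial_+=\{x_1+ih(x_1):x_1\ge0\}$.**

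**Lemma 4.1.** (a) $|\mathcal RF|_{\ell^1}\le C\|F\|$, and $|\mathcal RF|_{\ell^1}\le C\epsilon(\|F\|+\|F_x\|)$.

(b) Suppose $\|F\|_{-1}<\infty$, $F_1=0$ and $\mathcal RF=0$. Then $Hv=F$ has a solution, linear in $F$, with
$$\|v\|+\epsilon\|v_x\|_{-1}\le C\epsilon\|F\|_{-1}.$$

*Proof.* (a) On $\partial_+$, (3.2) gives $e^{k_n\sigma}|e^{ik_nx}|=e^{\epsilon k_ns}\le e^{ns}$. This proves the first bound. Integrating the factor $e^{ik_nx}$ by parts gains $k_n^{-1}\le\epsilon$ and proves the second.

(b) For $n=0$ use Lemma 2.1(b). Set $v_1=0$. For $n\ge2$, with $k=k_n$, set
$$2ik\,x^\nu v_n(x)=E_+(kx)\int_x^\infty E_-(ky)y^\nu F_n\,dy-E_-(kx)\int_x^\infty E_+(ky)y^\nu F_n\,dy.$$
This is the exponentially decaying solution of $-(\Delta+k^2)v_n=F_n$. The regular homogeneous solution is a multiple of $x^{-\nu}\operatorname{Re}E_+(kx)$ on $x>0$. So (2.4) is exactly the condition $\mathcal R_nF=0$, and $v_n$ is even and holomorphic on $\Sigma$.

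Let $x_1\ge\sigma_0/4$. In the integral containing $E_+(ky)$, go vertically up to $\partial_+$ and then follow $\partial_+$. Along this path,
$$|e^{ik(y-x)}|\,e^{-ns(y_1)}\le Ce^{-ns(x_1)}. \tag{4.4}$$
This is clear on the vertical part. On $\partial_+$ it follows from
$$y_2-x_2\ge h(y_1)-h(x_1)=\epsilon\big(s(x_1)-s(y_1)\big)$$
and $|n-\epsilon k|\le\frac12$. In the other integral, go down to the lower boundary instead.

Along either path, $\int|y/x|^\nu e^{-(y_1-x_1)/2}|dy|\le C$. By (4.3) and (4.4),
$$e^{ns(x_1)+x_1/2}\big(k|v_n(x)|+|v_n'(x)|\big)\le C\sup_{y\in\Sigma}e^{ns(y_1)+|y_1|/2}|F_n(y)|.$$

On $|x_1|\le\sigma_0/4$ the functions $h$ and $s$ are constant. If $0\le x_1<\sigma_0/4\le|x_2|$, the same estimate follows by starting the paths with a horizontal segment. The maximum principle covers the remaining square about $0$. Now sum over $n$, using $k_n\asymp n/\epsilon$. ∎

## 5. Changes of the nonlinearity that radiate into one harmonic

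**Lemma 5.1.** There are functions $\psi_m$, $m\ge2$, holomorphic on $D$, of class $C^2$ on $\overline D$ and real on $\mathbb R$, with the following properties.

* (a) $|\psi_m(w)|\le C(\epsilon\operatorname{dist}(w,\partial D))^{-1/2}|\rho(w)|$ on $D$, and $|\psi_m|\le e^{-c/\epsilon}|\rho|$ on $|w_2|\le c$.
* (b) $\|\psi_m(u)\|_{-1}\le C\epsilon^{-3/4}$.
* (c) $\sum_{n\ge2}|\mathcal R_n(\psi_m(u))-\delta_{nm}|\to0$ as $\epsilon\to0$, uniformly in $m,u,\sigma$.

*Proof.* **Construction.** Fix an almost analytic cutoff $\chi\in C_c^\infty(\mathbb C)$: it equals $1$ near $0$, and $\bar\partial\chi$ vanishes to infinite order on $\mathbb R$. Write $k=k_m$ and $z=P(w)-r_0-i\sigma$. On $\overline D$ define
$$q_m(w)=(k/\epsilon)^{1/2}\chi(z)\exp(-z^2/\epsilon-ikz),$$
extended by zero. Take the support of $\chi$ so small that, on the support of $q_m$,
$$|z|\le\tfrac14,\qquad|w-A(r_0+i\sigma)|\le\eta',\qquad w_1\in\operatorname{int}A(J_1),\qquad w_2\le-2c.$$
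There $z_2\le-c\operatorname{dist}(w,\partial D)$. Since $k\ge1/\epsilon$,
$$|\exp(-z^2/\epsilon-ikz)|\le\exp(-|z|^2/\epsilon-k|z_2|/2). \tag{5.1}$$

Because $P$ is holomorphic here, $\bar\partial$ falls only on $\chi$. On the support of $\bar\partial\chi$ we have $|z|\ge c$. Also, $\bar\partial\chi$ and its derivatives are $O(|z_2|^3)$. Hence, uniformly in $m$,
$$\|\bar\partial q_m\|_{C^2(\overline D)}\le Ce^{-c/\epsilon}\sup_{y\ge0}k^3y^3e^{-ky/2}\le Ce^{-c/\epsilon}.$$
Extend $\bar\partial q_m/\rho$ across $\partial D$ to a function $f_m$ on $\mathbb C$, supported in a fixed compact set, with $\|f_m\|_{C^2}\le Ce^{-c/\epsilon}$. Put
$$r_m=\rho\cdot\Big(\frac1{\pi w}*f_m\Big).$$
Then $q_m-r_m$ is holomorphic on $D$, and $\|r_m/\rho\|_{C^2}\le Ce^{-c/\epsilon}$. Define
$$\psi_m(w)=\lambda_m(q_m-r_m)(w)+\overline{\lambda_m(q_m-r_m)(\bar w)},$$
where the bounded complex constants $\lambda_m$ are chosen below. Property (a) follows from (5.1).

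**Proof of (b).** By symmetry it suffices to estimate (4.1) for $x_1,x_2\ge0$. Since $\rho(0)=0$, two integrations by parts bound the contribution of the $r_m$ terms by
$$Ce^{-c/\epsilon}\langle n\rangle^{-2}e^{-ns(x_1)-x_1/2}.$$
These terms are negligible in both (b) and (c).

By Lemma 3.1(c), $q_m(u)$ is supported in the contact region. The same lemma shows that $q_m(\bar u)=0$, because $\overline{u(x,t)}=u(\bar x,-\bar t)$.

For fixed $x$, put $Q(\theta)=q_m(u)e^{i\epsilon k\theta}$. By (3.6) and (5.1),
$$|Q|\le C(k/\epsilon)^{1/2}e^{-|z|^2/\epsilon-ck(\theta^2+\varrho)}.$$
The derivative $Q'$ obeys the same bound multiplied by $1+|z|/\epsilon+k|\theta|+k\varrho$. Therefore
$$\|Q\|_{L^1}\le C\epsilon^{-1/2},\qquad\|Q'\|_{L^1}\le C\epsilon^{-1/2}k^{1/2}.$$
Take the geometric mean of the trivial bound and the bound from one integration by parts. This gives
$$e^{ns(x_1)}\Big|\int q_m(u)e^{int}dt\Big|=\Big|\int Qe^{i(n-\epsilon k)\theta}d\theta\Big|\le C\epsilon^{-1/2}k^{1/4}\langle n-m\rangle^{-1/2}.$$
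Since $k\le m/\epsilon$ and $\sum_n\langle n\rangle^{-1}\langle n-m\rangle^{-1/2}\le Cm^{-1/4}$, property (b) follows.

**Proof of (c).** Up to the negligible terms, $\mathcal R_n(\psi_m(u))=\operatorname{Re}(\lambda_mI_{nm})$, where
$$I_{nm}=\frac{e^{k_n\sigma}}\pi\int_{\partial_+}\int_{t_2=s(x_1)}E_+(k_nx)x^\nu e^{int}q_m(u)\,dt\,dx.$$
On the support of the integrand, use the *real* coordinates $\theta$ and $\xi=x+\epsilon t-r_0-i\sigma$. By (3.5), $z=\xi+\theta^2\beta$. Thus
$$I_{nm}=\frac{e^{ik_nr_0}}\pi\iint e^{i(k_n-k_m)\xi}\,Q_{nm}\,d\xi\,d\theta,$$
where
$$Q_{nm}=(k/\epsilon)^{1/2}\alpha_n\chi(z)e^{-z^2/\epsilon-ik\theta^2\beta},\qquad\alpha_n=x^\nu e^{-ik_nx}E_+(k_nx)\,e^{i(n-\epsilon k_n)t}\,\frac{\partial x}{\partial\xi}.$$
By (4.3), $\alpha_n$ is bounded in $C^2$, uniformly in $n$. Using (5.1), $\operatorname{Im}\beta\le-c$ and $\xi^2\le2|z|^2+C\theta^4$, we obtain
$$|\partial_\xi^jQ_{nm}|\le C\epsilon^{-j/2}(k/\epsilon)^{1/2}e^{-c\xi^2/\epsilon-ck\theta^2},\qquad j=0,1,2. \tag{5.2}$$
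Here the factors $k\theta^2$ produced by differentiating $\beta$ are absorbed by the Gaussian.

For $n\ne m$, two integrations by parts in $\xi$ give
$$|I_{nm}|\le C\epsilon^{-1}|k_n-k_m|^{-2}\le C\epsilon\,|n-m|^{-2}.$$
For $n=m$, substitute $\xi=\epsilon^{1/2}\xi'$ and $\theta=k^{-1/2}\theta'$. By (5.2) and dominated convergence, uniformly as $\epsilon\to0$,
$$e^{-ik_mr_0}I_{mm}\to I_*:=e^{-i\pi\nu/2}(r_0+i\sigma)^\nu(i\beta_*)^{-1/2},\qquad\beta_*=\frac1{2\kappa(r_0+i\sigma)}.$$
The number $I_*$ is bounded away from zero. Choosing $\lambda_m=e^{-ik_mr_0}/I_*$ proves (c). ∎

For a real sequence $a=(a_m)_{m\ge2}\in\ell^1$, put $\psi_a=\sum a_m\psi_m$. This series converges locally uniformly on $D$ by (a). The series for $\psi_a(u)$ converges in $\|\cdot\|_{-1}$ by (b).

## 6. The linearized equation

Put $V_0=2bU_1+f_w(U_0,0)$.

**Proposition 6.1.** Let $V$ be symmetric, with $\|V-V_0\|\le C_1\epsilon$ for a fixed $C_1$. Let
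$$L=\epsilon^2H+2\epsilon bA\cos t+\epsilon^2V.$$
For small $\epsilon$ and every symmetric $F$ with $\|F\|<\infty$, there are a symmetric $v$ and a real $a\in\ell^1$ such that
$$Lv+\psi_a(u)=F\quad\text{on }\Omega,\qquad\|v\|+|a|_{\ell^1}\le C\epsilon^{-3}\|F\|.$$

*Proof.* **Removing the term of order $\epsilon$.** Define
$$B\cos nt=\frac{\cos(n+1)t}{2n+1}-\frac{\cos(n-1)t}{2n-1},\qquad S=1+\epsilon bAB.$$
Then $[\partial_t^2,B]=-2\cos t$ and $\|BF\|\le C\|F\|_{-1}$. Hence $S$ is invertible, and
$$\|(S^{-1}-1)F\|\le C\epsilon\|F\|_{-1}. \tag{6.1}$$
A direct computation gives $\epsilon^{-2}S^{-1}LS=H+\widetilde W$, where
$$\widetilde W=S^{-1}\big(2b^2A^2\cos t\,B+VS-\epsilon b\,((\Delta A)+2A'\partial_x)B\big).$$
Its leading part is $W=2b^2A^2\cos t\,B+V_0$, in the sense that
$$\|(\widetilde W-W)v\|\le C\epsilon(\|v\|+\|v_x\|_{-1}). \tag{6.2}$$
The operator $W$ is bounded for the norm $\|v\|$ and for the norm $\|v\|+\|v_x\|$.

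Let $\Pi$ be the projection onto the first harmonic. Since $B\cos t=\frac13\cos2t-1$, the computation in Lemma 2.2 gives
$$\Pi(H+W)(y(x)\cos t)=(\mathcal Ly)\cos t. \tag{6.3}$$

**Cancelling the radiation.** Put $\Gamma a=S^{-1}\psi_a(u)$. By Lemma 5.1, (6.1) and Lemma 4.1(a),
$$\|\Gamma a\|_{-1}\le C\epsilon^{-3/4}|a|_{\ell^1},\qquad\mathcal R\Gamma=1+o(1)\ \text{ in operator norm on }\ell^1.$$
Put $KF=(\mathcal L^{-1}F_1)\cos t$. Lemmas 2.1(a) and 4.1(a) give
$$\|KF\|+\|(KF)_x\|\le C\|F\|_{-1},\qquad|\mathcal RWKF|_{\ell^1}\le C\epsilon\|F\|_{-1}.$$
Therefore $\mathcal R(1-WK)\Gamma=1+o(1)$ is invertible on $\ell^1$. Given $F$, there is a unique $a$ with
$$\mathcal R(1-WK)(F-\Gamma a)=0,$$
and it satisfies $|a|_{\ell^1}\le C\|F\|$.

**Solving the equation.** Set $v^{(1)}=K(F-\Gamma a)$. Then $\|v^{(1)}\|+\|v^{(1)}_x\|\le C\epsilon^{-3/4}\|F\|$. By (6.3),
$$F^\perp:=F-\Gamma a-(H+W)v^{(1)}=(1-\Pi)(1-WK)(F-\Gamma a).$$
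This function has no first harmonic and no radiation, and $\|F^\perp\|_{-1}\le C\epsilon^{-3/4}\|F\|$. Lemma 4.1(b) gives $v^{(2)}$ with $Hv^{(2)}=F^\perp$ and
$$\|v^{(2)}\|+\epsilon\|v^{(2)}_x\|_{-1}\le C\epsilon^{1/4}\|F\|.$$
The remaining error is
$$(H+\widetilde W)(v^{(1)}+v^{(2)})+\Gamma a-F=(\widetilde W-W)v^{(1)}+\widetilde Wv^{(2)}.$$
By (6.2), its norm $\|\cdot\|$ is at most $C\epsilon^{1/4}\|F\|$.

All these operations are linear in $F$, so a Neumann series removes the error. Applied to $S^{-1}F$, this yields $\tilde v$ and $a$ with
$$(H+\widetilde W)\tilde v+\Gamma a=S^{-1}F,\qquad\|\tilde v\|\le C\epsilon^{-3/4}\|F\|,\qquad|a|_{\ell^1}\le C\|F\|.$$
Take $v=\epsilon^{-2}S\tilde v$. ∎

## 7. Proof of Theorem 4

Put $\sigma_j=(1+2^{-j})\sigma_0/2$ and $\delta_j=c_0\epsilon2^{-j}$. By (3.3), we can fix $c_0\in(0,\frac12)$ so that, for every $u\in\mathcal U$, the $4\delta_j$-neighborhoods of $\Omega(u,\sigma_{j+1})$ and $D(u,\sigma_{j+1})$ lie in $\Omega(u,\sigma_j)$ and $D(u,\sigma_j)$, respectively.

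We construct $u_j\in\mathcal U$ and $\gamma_j$ inductively, with the following properties.

* The function $u_j$ is holomorphic near the closure of $\Omega_j=\Omega(u_j,\sigma_j)$.
* The function $\gamma_j$ is holomorphic near the closure of $D_j=D(u_j,\sigma_j)$, real on $\mathbb R$, and $O(w^2)$ at $0$. Moreover $\|\gamma_j-\gamma_0\|_{C^4(D_j)}\le\epsilon^3$.
* The error $e_j=\|\mathcal F(u_j,\gamma_j)\|$, measured on $\Omega_j$, satisfies $e_j\le\delta_j^{22}$.

The composition $\gamma_j(u_j)$ is defined by Lemma 3.1(b). For $j=0$, (4.2) gives $e_0\le C\mathcal E\le\delta_0^{22}$ when $\epsilon$ is small.

**The correction.** The linearization of $\mathcal F$ with respect to $u$ at $(u_j,\gamma_j)$ is the operator $L$ of Proposition 6.1, with
$$V=2b(u_j-U_0)/\epsilon+f_w(u_j,\epsilon)+\epsilon^{-2}\gamma_j'(u_j).$$
By (4.2), $\|V-V_0\|\le C_1\epsilon$, with $C_1$ independent of $j$. We therefore obtain $v$ and $\psi=\psi_a$ such that
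$$Lv+\psi(u_j)=-\mathcal F(u_j,\gamma_j),\qquad\|v\|+|a|_{\ell^1}\le C\epsilon^{-3}e_j. \tag{7.1}$$

Let $\Omega'=\Omega(u_j,\sigma_{j+1})$ and $D'=D(u_j,\sigma_{j+1})$. Let $D''$ be the $2\delta_j$-neighborhood of $D'$.

Mollifying an indicator function gives a symmetric cutoff $\Theta$, independent of $t_1$, with $|\partial^\alpha\Theta|\le C\delta_j^{-|\alpha|}$. We take it equal to $1$ on the $2\delta_j$-neighborhood of $\Omega'$ and supported in the $3\delta_j$-neighborhood. Set
$$u_{j+1}=u_j+\Theta v,\qquad\gamma_{j+1}=\gamma_j+\psi.$$
By (7.1), Lemma 5.1(a) and Cauchy estimates,
$$|\Theta v|_6+\|\psi\|_{C^4(D'')}+|a|_{\ell^1}\le\delta_j^{-10}e_j\le\delta_j^{12}. \tag{7.2}$$
Since $\sum_j\delta_j^{12}\le\epsilon^3$, summing (7.2) over the steps so far shows that $u_{j+1}\in\mathcal U$.

By (3.4), the domains $\Omega_{j+1}$ and $D_{j+1}$ lie in the $\delta_j$-neighborhoods of $\Omega'$ and $D'$. In particular, they lie in $\Omega_j$ and $D_j$. So $u_{j+1}$ and $\gamma_{j+1}$ have the required holomorphy. The bound on $\gamma_{j+1}-\gamma_0$ follows by summing (7.2).

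**The new error.** Lemma 3.1(b) gives $u_{j+1}(\Omega_{j+1})\subset D_{j+1}$. On $\Omega_{j+1}$, the segment from $u_j$ to $u_{j+1}=u_j+v$ therefore lies in $D''\subset D_j$. By (7.1) and Taylor's formula,
$$\mathcal F(u_{j+1},\gamma_{j+1})=v^2\int_0^1(1-y)(G_\epsilon+\gamma_j)''(u_j+yv)\,dy+v\int_0^1\psi'(u_j+yv)\,dy.$$
Using (4.2) and (7.2), we get, for small $\epsilon$,
$$e_{j+1}\le C(\delta_j^{-10}e_j)^2\le C\delta_j^2e_j\le2^{-22}e_j\le\delta_{j+1}^{22}.$$
This closes the induction.

**Convergence.** The last inequality also gives
$$\sum_j\delta_j^{-10}e_j\le C\epsilon^{-10}\mathcal E.$$
Every $\Omega_j$ contains $\{|x_2|<c,\ |t_2|<c\epsilon\}$, and every $D_j$ contains $\{|w_2|<c\}$. By (7.2) and the second bound in Lemma 5.1(a), the sequences $u_j$ and $\gamma_j$ converge uniformly on these domains. Their limits $u,\gamma$ are holomorphic and satisfy the estimates of Theorem 4, after decreasing $c$. Since $e_j\to0$, we have $\mathcal F(u,\gamma)=0$ at real points.

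**The odd case.** Here $u_j(\Omega_j)=-u_j(\Omega_j)$, so we may replace each domain $D$ in this section by $D\cap(-D)$. The operator $L$ commutes with the shift $t\mapsto t+\pi$, and $\mathcal F(u_j,\gamma_j)$ changes sign under it. Hence (7.1) remains true if $v$ and $\psi$ are replaced by
$$\tfrac12\big(v(x,t)-v(x,t+\pi)\big)\qquad\text{and}\qquad\tfrac12\big(\psi(w)-\psi(-w)\big).$$
All estimates are unchanged, and every iterate stays in the odd case. This completes the proof of Theorem 4, and hence of Theorems 1–3. ∎

## References

[BCLS] C. Blank, M. Chirilus-Bruckner, V. Lescarret, G. Schneider, *Breather solutions in periodic media*, Comm. Math. Phys. 302 (2011).

[BMW] B. Birnir, H. P. McKean, A. Weinstein, *The rigidity of sine-Gordon breathers*, Comm. Pure Appl. Math. 47 (1994).

[D1] J. Denzler, *Nonpersistence of breather families for the perturbed sine Gordon equation*, Comm. Math. Phys. 158 (1993), 397–430.

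[D2] J. Denzler, *Second order nonpersistence of the sine Gordon breather under an exceptional perturbation*, Ann. Inst. H. Poincaré Anal. Non Linéaire 12 (1995), 201–239.

[D3] J. Denzler, *A hypergeometric function approach to the persistence problem of single sine-Gordon breathers*, Trans. Amer. Math. Soc. 349 (1997), 4053–4083.

[F] G. Fodor, *A review on radiation of oscillons and oscillatons*, arXiv:1911.03340.

[GGSZ] O. M. L. Gomide, M. Guardia, T. M. Seara, C. Zeng, *On small breathers of nonlinear Klein-Gordon equations via exponentially small homoclinic splitting*, arXiv:2107.14566.

[Ki] S. Kichenassamy, *Breather solutions of the nonlinear wave equation*, Comm. Pure Appl. Math. 44 (1991), 789–818.

[Kw] M. K. Kwong, *Uniqueness of positive solutions of $\Delta u-u+u^p=0$ in $\mathbb R^n$*, Arch. Rational Mech. Anal. 105 (1989).

[LR] M. Lewin, S. Rota Nodari, *The double-power nonlinear Schrödinger equation and its generalizations: uniqueness, non-degeneracy and applications*, arXiv:2006.02809.

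[Lu] N. Lu, *Small generalized breathers with exponentially small tails for Klein-Gordon equations*, arXiv preprint, 2013.

[Ma] R. Mandel, *A uniqueness result for the Sine-Gordon breather*, arXiv:2102.01369.

[Mo] J. Moser, *Convergent series expansions for quasi-periodic motions*, Math. Ann. 169 (1967).

[MS] R. Mandel, D. Scheider, *Variational methods for breather solutions of nonlinear wave equations*, arXiv:2009.02028.

[Sc] D. Scheider, *Breather solutions of the cubic Klein-Gordon equation*, arXiv:2001.04108.

[SK] H. Segur, M. D. Kruskal, *Nonexistence of small-amplitude breather solutions in $\phi^4$ theory*, Phys. Rev. Lett. 58 (1987).

[W] M. I. Weinstein, *Modulational stability of ground states of nonlinear Schrödinger equations*, SIAM J. Math. Anal. 16 (1985).
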